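\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Ah}{A_{\mathsf h}}
\newcommand{\bA}{\mathbf A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\sK}{\mathscr K}
\newcommand{\cc}{\mathsf c}
\newcommand{\PP}{\mathsf P}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lessapprox}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}}

\begin{document}

\title[Correlations of the corrector]{Sharp asymptotics for the correlations of the corrector, without uniform ellipticity}
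\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mourrat and Otto identified the two-point function of the corrector on $\Z^d$, $d\ge3$, up to an error $|x|^{1-d}\log^2|x|$, for independent, uniformly elliptic conductances that are smooth functions of Gaussian variables. We show that the error is $O(|x|^{-d})$, that this is optimal, and that the two-point function has an asymptotic expansion to every order. The result holds for every percolating law of independent conductances, with no ellipticity or moment condition. It also holds for rapidly mixing conductances with finite positive and negative moments, which confirms a prediction of Mourrat and Otto.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a random field of conductances on $\Z^d$, $d\ge3$. The corrector in the direction $\xi\in\R^d$ is the stationary solution of
\[
\nabla^*A(\xi+\nabla\phi_\xi)=0 .
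\]
It determines the homogenized matrix $\Ah$, and its correlations are the simplest quantity through which the randomness remains visible on large scales. Mourrat and Otto \cite[Theorem 2.1]{MO} proved that
\begin{equation}\label{eMO}
\bigl|\la\phi_\xi(0)\phi_\xi(x)\ra-\sK_\xi(x)\bigr|\le C\,\frac{\log^2(2+|x|)}{|x|^{d-1}},
\end{equation}
where
\begin{equation}\label{defK}
\sK_\xi(x)=\int\nabla\mathcal G_{\mathsf h}(y)\cdot\mathsf Q^{(\xi)}\nabla\mathcal G_{\mathsf h}(y-x)\dd y ,
\end{equation}
$\mathcal G_{\mathsf h}$ is the Green function of $-\nabla\cdot\Ah\nabla$, and $\mathsf Q^{(\xi)}$ is a symmetric matrix. Their proof uses the Helffer--Sj\"ostrand representation. It requires uniformly elliptic conductances that are smooth functions of independent Gaussian variables. In the last remark of their Section 2, they predict that \eqref{eMO} remains true under finite range of dependence, and more generally for sufficiently mixing environments.

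We prove this prediction, with the right-hand side of \eqref{eMO} replaced by the optimal bound $C|x|^{-d}$. We also remove uniform ellipticity. For independent conductances, the only assumption left is that the edges of positive conductance percolate. In each case $\sK_\xi$ is the first term of a complete asymptotic expansion, in which logarithms and odd orders are absent below the order $|x|^{2-2d}$.

The proof goes as follows. Given a large scale $L$, we replace the medium by an operator whose range and ellipticity ratio are $L^{o(1)}$, and we solve exactly for the frequencies larger than $1/L$. In the equation for the remaining frequencies, the randomness has size $L^{-\alpha}$ for a small $\alpha>0$. Finitely many Feynman diagrams therefore describe the correlations up to any given power of $1/L$. Each diagram is almost annihilated, near the zero frequency, by certain polynomials in the generator of dilations. These polynomials do not depend on $L$, so that the same property passes to the true correlations.

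\subsection*{Related works}
Three lines of work are relevant.

The first concerns fluctuations in uniformly elliptic media. Stationary correctors were constructed in \cite{GO}. The scaling limit of the corrector was obtained in \cite{MN}, and in \cite{AKM,GO2} for continuum equations with finite range of dependence; see also \cite{DGO}. Duerinckx and Otto \cite{DO} describe the covariances of macroscopic averages to relative order $d/2$ for Gaussian coefficients, and Chatzigeorgiou \cite{Ch} bounds the correlations of distant averages of the homogenization commutator. These works treat spatial averages. To our knowledge, \eqref{eMO} has remained the best pointwise asymptotic formula.

The second concerns degenerate media. Quantitative homogenization on the percolation cluster, and optimal bounds on the size of its corrector, are due to \cite{AD,Da}. For moment bounds with unbounded conductances, see \cite{GQ}. We borrow from \cite{Ma,BP,ABDH} the idea of taking the trace of the network on a well-connected subset. The subset we use is that of \cite{ABDH}.

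The third is the Fourier analysis of averaged quantities, which goes back to \cite{CN}. At small ellipticity contrast, the perturbation series for the averaged Green function was studied in \cite{Bo,KL}, and the sharp decay of the effective kernel was obtained in \cite{BL}. A partial result at arbitrary contrast is in \cite{Du}. Our series is of the same kind, but its small parameter is produced by coarse-graining, in the spirit of \cite{AKM,AK}. It is written in the polarization variables of Hashin and Shtrikman \cite{HS}. Its main probabilistic input is a suboptimal algebraic estimate, of the type first proved by Yurinski\u{\i} \cite{Yu}. The principle that Feynman integrals behave like powers times logarithms goes back to Weinberg \cite{We}; we prove the version that we need.

\subsection*{Organization of the paper}
Section~\ref{sset} contains the statements. In Section~\ref{sred} we approximate the medium by elliptic operators, and in Section~\ref{scoarse} we eliminate the high frequencies. The diagrams are analyzed in Section~\ref{sdiag}. The main theorem is proved in Section~\ref{sproof}, and its optimality in Section~\ref{sopt}. Two elementary facts about asymptotic expansions are left to the Appendix.

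\section{Precise setting and results}\label{sset}

Let $d\ge3$, and let $\mathbb B$ be the set of nearest-neighbor edges of $\Z^d$. We identify a function $F$ on $\mathbb B$ with the vector field $F_i(x)=F((x,x+\mathbf e_i))$. We set $\nabla_if(x)=f(x+\mathbf e_i)-f(x)$, and $\nabla^*$ is the adjoint of $\nabla$. The ball of center $x$ and radius $r$ for the supremum norm is $B_r(x)$, and $B_r=B_r(0)$.

The conductances $a=(a_e)\in\Omega=[0,\infty)^{\mathbb B}$ have a translation-invariant law $\mathbb P$, with expectation $\la\cdot\ra$. The operator $A$ is the multiplication by $a$. For $U\subset\Z^d$, let $a_U$ be the family of conductances of the edges $(x,x+\mathbf e_i)$, $x\in U$. We say that $\mathbb P$ is \emph{rapidly mixing} if there is $\kappa<\infty$ such that, for every $k$ and all disjoint finite sets $U,U'$,
\begin{equation}\label{emix}
\bigl\|\mathrm{Law}(a_U,a_{U'})-\mathrm{Law}(a_U)\otimes\mathrm{Law}(a_{U'})\bigr\|_{\rm TV}\le C_k\,(|U|+|U'|)^\kappa\operatorname{dist}(U,U')^{-k}.
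\end{equation}
This holds under finite range of dependence, and it implies ergodicity. We assume one of the following.
\begin{itemize}
\item[(A)] The law $\mathbb P$ is rapidly mixing, and $\la a_e^k+a_e^{-k}\ra<\infty$ for all $e$ and $k$.
\item[(B)] The conductances are independent and identically distributed, and $\mathbb P[a_e>0]$ exceeds the critical probability for bond percolation on $\Z^d$.
\end{itemize}

An edge is \emph{open} if its conductance is positive. Let $\cC$ be the infinite open cluster. Let $[x]$ be the point of $\cC$ closest to $x$ in the supremum norm, ties being broken lexicographically. A \emph{stationary field} is a function of $(x,a)$ that is invariant under the simultaneous translation of $x$ and $a$. The \emph{corrector} $\phi_\xi$ is a centered, square-integrable stationary field such that $u(x)=\xi\cdot x+\phi_\xi(x)$ satisfies
\begin{equation}\label{ecorr}
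\nabla^*A\nabla u=0\quad\text{on }\cC,\qquad u(x)=u([x])\quad(x\in\Z^d).
\end{equation}
The second condition only serves to define $\phi_\xi$ outside $\cC$. It is void when the conductances are positive. The homogenized matrix is given by
\begin{equation}\label{eAh}
\xi\cdot\Ah\xi=\bigl\la\mathbf 1_{0\in\cC}\,\nabla u(0)\cdot(A\nabla u)(0)\bigr\ra .
\end{equation}

\begin{thm}[Expansion of the correlations]\label{tmain}
Assume {\rm(A)} or {\rm(B)}, and let $\xi\in\R^d$. The corrector exists and is unique, and $\Ah$ is finite and positive definite. There are a positive semi-definite matrix $\mathsf Q^{(\xi)}$ and a constant $C$ such that, with $\sK_\xi$ as in \eqref{defK},
\begin{equation}\label{emain}
\bigl|\la\phi_\xi(0)\phi_\xi(x)\ra-\sK_\xi(x)\bigr|\le\frac C{|x|^d}\qquad(x\in\Z^d\setminus\{0\}).
\end{equation}
More precisely, there are smooth functions $\sK_{k,j}$ on $\R^d\setminus\{0\}$, homogeneous of degree $2-d-k$, such that for every $n$ and every $x\in\Z^d\setminus\{0\}$,
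\begin{equation}\label{efull}
\Bigl|\la\phi_\xi(0)\phi_\xi(x)\ra-\sum_{k=0}^{n-1}\sum_{j=0}^{\lfloor k/d\rfloor}\sK_{k,j}(x)\log^j|x|\Bigr|\le C_n\frac{\log^{\lfloor n/d\rfloor}(2+|x|)}{|x|^{d-2+n}} .
\end{equation}
We have $\sK_{0,0}=\sK_\xi$. For odd $k<d$, we have $\sK_{k,0}=0$. For even $k<d$, the function $\sK_{k,0}$ is, away from the origin, the inverse Fourier transform of a polynomial divided by a power of $p\cdot\Ah p$.
\end{thm}

\begin{prop}[Optimality]\label{popt}
Let $a_e=1+\delta b_e$, where the $b_e$ are independent, with a common symmetric law on $[-1,1]$ of positive variance. Let $\xi=\mathbf e_1$. For all sufficiently small $\delta>0$, we have $\sK_{2,0}\neq0$, so that the left-hand side of \eqref{emain} is not $o(|x|^{-d})$. Moreover, the term $k=d$ in \eqref{efull} is nonzero if $d$ is odd, and $\sK_{4,1}\ne0$ if $d=4$.
\end{prop}

\begin{rem}
The setting of \cite{MO} is a special case of both (A) and (B). There, $\mathsf Q^{(\xi)}$ is the matrix computed in \cite{MO}, since the leading term of an expansion is unique. Proposition~\ref{popt} applies within that setting, with $b_e$ the hyperbolic tangent of a Gaussian variable.
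\end{rem}

\begin{rem}
Assumption (B) includes supercritical Bernoulli percolation, as well as laws with arbitrarily heavy tails at zero and at infinity. In general we obtain $\mathsf Q^{(\xi)}$ as a limit, and we do not study its nondegeneracy.
\end{rem}

From now on $\xi$ is fixed, and $L$ is a large real parameter. We write $X\les Y$ if $X\le C_\varepsilon L^\varepsilon Y$ for every $\varepsilon>0$. The constant, and the threshold above which $L$ is taken, may depend on exponents, orders of derivatives and numbers of factors. They do not depend on points, frequencies or the configuration $a$. A quantity is $O(L^{-\infty})$ if it is $O(L^{-k})$ for every $k$.

\section{Reduction to elliptic operators}\label{sred}

A \emph{network} is a triple $(\cN,\cc,\PP)$. Here $\cN\subset\Z^d$, the function $\cc:\Z^d\times\Z^d\to[0,\infty)$ is symmetric and vanishes outside $\cN\times\cN$, and each $\PP(x,\cdot)$, $x\in\Z^d$, is a probability measure on $\cN$, equal to $\delta_x$ if $x\in\cN$. A function $u$ on $\Z^d$ is \emph{harmonic} for the network if
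\[
u=\PP u\qquad\text{and}\qquad\sum_y\cc(x,y)(u(y)-u(x))=0\quad(x\in\cN).
\]

\begin{prop}[Trace on a well-connected set]\label{ptrace}
There is a network, depending covariantly on $a$, whose harmonic functions are almost surely the solutions of \eqref{ecorr}. Outside an event of probability $O(r^{-\infty})$, it has the following properties.
\begin{itemize}
\item[(i)] The functions $\cc(0,\cdot)$ and $\PP(0,\cdot)$ are supported in $B_r$ and bounded by $r$. They coincide with functions $\cc'_r(0,\cdot)$ and $\PP'_r(0,\cdot)$ that depend only on $a_{B_r}$.
\item[(ii)] Any two points of $\cN\cap B_{2r}$ are joined in $B_{9r}$ by a chain of steps $(x,y)$ with $\cc(x,y)\ge1/r$.
\end{itemize}
\end{prop}

\begin{proof}
Under (A), we take $\cN=\Z^d$ and $\cc=a$, and use Chebyshev's inequality and a union bound. We now assume (B). Given a small $\tau>0$, we call an open edge \emph{tame} if every edge that shares an endpoint with it, itself included, has conductance in $\{0\}\cup[\tau,1/\tau]$. Let $\cN$ be the union of the infinite clusters of tame edges.

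\step1 We use the following standard fact on supercritical percolation, see \cite[Section 7.4]{Gr} and \cite{Pi}. With probability at least $1-Ce^{-cn}$, an open path joins $B_{n-1}$ to $\partial B_{2n+1}$, and all the points of $B_n$ that are joined to $\partial B_{2n}$ belong to a single open cluster of $B_{2n}$.

Call a site $x$ \emph{good} if the translate of this event by $x$ occurs, and all edges touching $B_{2n}(x)$ have conductance in $\{0\}\cup[\tau,1/\tau]$. We then write $\cC_x$ for the distinguished cluster of $B_{2n}(x)$. Its edges are tame, and $\cC_x$ meets $\cC_{x'}$ if $x,x'$ are good neighbors. Taking $n$ large and then $\tau$ small, we ensure that a site is bad with probability at most $(11n)^{-d}/2$.

Two sites are $*$-adjacent if their supremum distance is $1$. Along a $*$-path of bad sites starting at $x_0$, let $x_{j+1}$ be the point that follows the last visit to $B_{5n}(x_j)$. These points are at mutual distance more than $5n$, and such sites are bad independently. Given $x_j$, there are at most $(11n)^d$ choices for $x_{j+1}$. Hence the event $\mathcal E_r$ that $B_{8r}$ contains no bad $*$-path of diameter at least $r/2$ has probability at least $1-Ce^{-cr}$.

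\step2 We claim that on $\mathcal E_r$, any two lattice paths in $B_{8r}$ of diameter at least $r$ are joined by a path of good sites in $B_{8r}$. A single bad $*$-component of $B_{8r}$ does not separate them, because it lies in a box of side less than $r/2$. It thus suffices to show that if two sets $X_1,X_2$ at supremum distance at least $2$ do not separate them, then neither does $X_1\cup X_2$.

We argue as in \cite{Ti}. Add two vertices, each adjacent to all the sites of one of the two paths. Let $\gamma_i$ join the new vertices and avoid $X_i$. Modulo $2$, the cycle $\gamma_1+\gamma_2$ is a sum of plaquettes and triangles, none of which meets both $X_1$ and $X_2$. Add to $\gamma_1$ those that meet $X_2$. This is the same as adding the others to $\gamma_2$. The resulting set of edges avoids $X_1\cup X_2$ and joins the two new vertices, which proves the claim.

\step3 Let $r\ge4n$. A good site $x$ on an open path of diameter at least $r$ belongs to $\cC_x$. On $\mathcal E_r$, any two open paths in $B_{8r}$ of diameter at least $r$ are therefore joined by a tame path in $B_{9r}$. Applying Step 2 to a path in $B_r$ and a path in $\partial B_{8r}$, we also find a tame path from $B_{2r}$ to $\partial B_{4r}$.

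On $\bigcap_{j\ge0}\mathcal E_{2^jr}$, the tame paths found at successive scales are joined to one another, so they lie in $\cN$. On this event, $\cN$ meets $B_{2r}$, and it meets every open path in $B_{8r}$ of diameter at least $r$. Moreover, a point of $B_{7r}$ belongs to $\cC$ (respectively $\cN$) if and only if an open (respectively tame) path leads from it to distance $r$. Finally, any two points of $\cN\cap B_{2r}$ are joined by a tame path in $B_{9r}$.

In particular, the open components of $\cC\setminus\cN$, which we call \emph{holes}, are almost surely finite. Let $\PP(x,\cdot)$ be the law of the first point of $\cN$ visited by the random walk among the conductances started at $[x]$. For $x,y\in\cN$, let $\cc(x,y)=\sum_{z\sim x}a_{xz}\PP(z,y)$. This is symmetric by reversibility. It is at least $\tau$ on the tame edges of $\cN$, and $\sum_y\cc(x,y)\le2d/\tau$. Since the holes are finite, harmonicity for this network is equivalent to \eqref{ecorr}. The previous paragraph gives (ii), and it gives (i) with $9r$ in place of $r$, which suffices.
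\end{proof}

We next construct a network that is local and well connected for \emph{every} configuration. Define $\cc_r'(x,\cdot)$ and $\PP_r'(x,\cdot)$ by translation. We may assume that they are always supported in $B_r(x)$, that $0\le\cc'_r\le r$, and that $\PP_r'(x,\cdot)$ is a probability measure. We make three modifications.
\begin{enumerate}
\item Let $\PP_L(x,\cdot)=\PP_r'(x,\cdot)$ if this measure is supported in $\{y:\PP_r'(y,y)=1\}$, and let $\PP_L(x,\cdot)=\delta_x$ otherwise. Set $\cN_L=\{x:\PP_L(x,x)=1\}$.
\item Give each pair $x,y\in\cN_L$ the conductance $\min(\cc_r'(x,y),\cc_r'(y,x))$.
\item For every $z$ around which property (ii) fails for these conductances, reset to $1$ the conductances of all pairs in $\cN_L\cap B_{2r}(z)$. Call the result $\cc_L$.
\end{enumerate}
The new network has range at most $4r$, and it satisfies (ii) around every point. The functions $\cc_L(0,\cdot)$ and $\PP_L(0,\cdot)$ depend only on $a_{B_{20r}}$. By a union bound,
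\begin{equation}\label{eagree}
\mathbb P\bigl[\cc_L(0,\cdot)\ne\cc(0,\cdot)\text{ or }\PP_L(0,\cdot)\ne\PP(0,\cdot)\bigr]
\end{equation}
is $O(r^{-\infty})$. We choose $r=\lceil L^{1/j}\rceil$, where $j=j(L)$ tends to infinity so slowly that \eqref{eagree} is at most $L^{-j}$. Then $r\les1$, and \eqref{eagree} is $O(L^{-\infty})$.

For a vector field $F$, let $F[x,y]$ be its line integral from $x$ to $y$ along the path that adjusts the coordinates in order. Let $\operatorname{curl}F$ be its circulation around a plaquette. We define a symmetric operator $\bA_L$ on $\ell^2(\Z^d;\R^d)$ by
\begin{equation}\label{eform}
(F,\bA_LF)=\frac12\sum_{x,y}\cc_L(x,y)F[x,y]^2+\sum_x\Bigl(\sum_y\PP_L(x,y)F[x,y]\Bigr)^2+\sum_{\text{plaquettes}}(\operatorname{curl}F)^2 .
\end{equation}
If $F=\nabla u$, the last sum vanishes and the second one is $\sum_x(u-\PP_Lu)^2(x)$. Testing first with $\delta_x$ for $x\notin\cN_L$, and then for $x\in\cN_L$, we see that $\nabla^*\bA_L\nabla u=0$ if and only if $u$ is harmonic for $(\cN_L,\cc_L,\PP_L)$.

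\begin{prop}[Properties of $\bA_L$]\label{pell}
There is a number $r\le\Lambda\les1$ such that the following holds.
\begin{itemize}
\item[(i)] For every $a\in\Omega$, we have $2/\Lambda\le\bA_L\le\Lambda$. The kernel $\bA_L(x,\cdot)$ is supported in $B_\Lambda(x)$ and depends only on $a_{B_\Lambda(x)}$.
\item[(ii)] Uniformly in $L'\in[L,2L]$, we have $\mathbb P[\bA_L(0,\cdot)\ne\bA_{L'}(0,\cdot)]=O(L^{-\infty})$.
\item[(iii)] For every $a\in\Omega$ and $e\in\mathbb B$, the solution $\nabla g\in\ell^2$ of $\nabla^*\bA_L\nabla g=\nabla^*\delta_e$ can be written as $H_1+H_2$, with $\|H_1\|_{\ell^1}\les L$ and $\|H_2\|_{\ell^2}\les L^{-1/6}$.
\end{itemize}
\end{prop}

\begin{proof}
We take $\Lambda=Cr^C$, with $C=C(d)$ large. In (i), only the lower bound needs an argument. Let $e=(x,x')$ be an edge, and set $u(y)=F[x,y]$. For $y,z\in B_{9r}(x)$, the difference between $F[y,z]$ and $u(z)-u(y)$ is a signed sum of at most $Cr^2$ values of $\operatorname{curl}F$ in this box. Moreover,
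\[
|F(e)|\le|u-\PP_Lu|(x)+|u-\PP_Lu|(x')+\max_{y,z\in\cN_L\cap B_{2r}(x)}|u(y)-u(z)| .
\]
We estimate the maximum along the chains of Proposition~\ref{ptrace}(ii), which exist for $\cc_L$. This bounds $F(e)^2$ by a power of $r$ times the sum of the terms of \eqref{eform} located in $B_{9r}(x)$. Summing over $e$ gives (i). Part (ii) follows from \eqref{eagree} and a union bound.

For (iii), we have $\|\nabla g\|_{\ell^2}\les1$. By the Sobolev inequality, and since $2d/(d-2)\le6$, we can fix the additive constant so that $\|g\|_{\ell^6}\les1$. Let $t=L^{-1/3}$, $g_t=\max(-t,\min(g,t))$ and $v=\PP_Lg_t$. Then $v=\PP_Lv$, $v=g_t$ on $\cN_L$, and $|v|\le t$. Since truncation is monotone and $1$-Lipschitz,
\[
(\nabla v,\bA_L\nabla v)\le(\nabla v,\bA_L\nabla g)=\nabla v(e)\le2t .
\]
Thus $H_2=\nabla v$ satisfies the required bound. Testing the equation with $\delta_x$, $x\notin\cN_L$, shows that $g=\PP_Lg$ except at the endpoints of $e$. Apart from these two points, $g-v=\PP_L(g-g_t)$ is supported within distance $r$ of $\{|g|>t\}$. Hence $H_1=\nabla(g-v)$ is supported on $\les t^{-6}$ edges, and the Cauchy--Schwarz inequality gives $\|H_1\|_{\ell^1}\les t^{-3}=L$.
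\end{proof}

\section{Elimination of the high frequencies}\label{scoarse}

For a stationary field $F$, we write $\|F\|_q=\la|F(0)|^q\ra^{1/q}$. A covariant operator whose kernel is bounded by a summable function of $x-y$ acts on stationary fields. Operator inequalities that it satisfies on $\ell^2$ for every $a$ remain true on $L^2(\Omega)$, as one sees by restricting a field to a large box.

Let $\T^d=[-\pi,\pi)^d$, with its normalized Lebesgue measure. By the spectral theorem for the translations, every bounded Borel symbol $m$ on $\T^d$ acts on square-integrable stationary fields. We use the same letter for the symbol and the operator. Mikhlin's theorem and transference \cite{CW} give the following: if $m(0)=0$ and $|\partial^\beta m(p)|\le|p|^{-|\beta|}$ for $p\neq0$ and $|\beta|\le d+1$, then the norm of $m$ on $L^q(\Omega)$ is at most $C(d,q)$, for $1<q<\infty$.

The symbol of $\nabla$ is the column vector $D(p)=(e^{ip_j}-1)_j$. The symbol $\Gamma=DD^*/|D|^2$, with $\Gamma(0)=0$, is the orthogonal projection onto the closure of the gradients. We call the fields in its range \emph{potential}.

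Fix a smooth radial function $0\le\chi_0\le1$, equal to $1$ for $|p|\le1$ and to $0$ for $|p|\ge2$. Let $\chi(p)=\chi_0(Lp)$ and $\eta(p)=\chi_0(Lp/2)$, so that $\eta\chi=\chi$. On $\ell^2(\Z^d;\R^d)$ we define
\[
V=\bA_L-\Lambda^{-1},\qquad T=\bigl(V^{-1}+\Lambda(1-\chi)\Gamma\bigr)^{-1},\qquad M=V^{-1}T=1-\Lambda(1-\chi)\Gamma T .
\]
The operator $T$ is symmetric, and $(2\Lambda)^{-1}\le T\le\Lambda$. Its mean $\bar T=\la T\ra$ is a convolution. We set $W=T-\bar T$. If primes refer to a second configuration $a'$, then
\begin{equation}\label{eres}
T'-T=M'^*(V'-V)M,\qquad M'-M=-\Lambda(1-\chi)\Gamma(T'-T).
\end{equation}
If $a$ and $a'$ agree outside $U$, the kernel of $V'-V$ is supported in $U^+\times U^+$, where $U^+$ is the $\Lambda$-neighborhood of $U$.

\begin{prop}[Locality]\label{ploc}
For every $k$ and $\beta$,
\begin{equation}\label{eker}
|T(x,y)|+|M(x,y)|\les(1+|x-y|/L)^{-k},\qquad|\partial^\beta\bar T(p)|\les L^{|\beta|}.
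\end{equation}
Any joint cumulant of entries of $W(x_1,y_1),\dots,W(x_n,y_n)$ is $\les L^d(1+\rho/L)^{-k}$ in absolute value, where $\rho$ is the diameter of the set of all the $x_i$ and $y_i$.
\end{prop}

\begin{proof}
Conjugate the operators by the multiplication by $e^{it\cdot x}$. The $t$-derivatives of the conjugate of $V$ have norm $\les1$. Those of order $\beta$ of the conjugate of $(1-\chi)\Gamma$ have norm at most $CL^{|\beta|}$, since conjugation translates the symbol. Differentiating the inverses, we find that the operators with kernels $(x-y)^\beta T(x,y)$ and $(x-y)^\beta M(x,y)$ have norm $\les L^{|\beta|}$. Taking matrix entries and expectations gives \eqref{eker}. The same argument shows that the kernel of $V^{-1}$ decays rapidly.

For the cumulants we may assume that $\rho\ge C_nL$. If $|x_i-y_i|\ge\rho/4$ for some $i$, we use \eqref{eker}. Otherwise the $x_i$ split into two nonempty groups at distance at least $\rho/(2n)$. In $W(x_i,y_i)$, replace by $1$ the conductances at distance more than $\rho/(6n)$ from $x_i$. By \eqref{eres} and \eqref{eker}, the error is $\les L^d(\rho/L)^{-k}$. By \eqref{emix}, making the two groups independent then changes each joint moment by $\les\rho^{-k}$. For two independent groups the cumulant vanishes.
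\end{proof}

\begin{prop}[Smallness at low frequencies]\label{psmall}
Let $\alpha=1/(24d)$. For $2\le q<q'<\infty$ and every stationary field $F$,
\[
\|\eta W\eta F\|_q\les L^{-\alpha}\|F\|_{q'} .
\]
\end{prop}

\begin{proof}
By H\"older's inequality, it suffices to show that $\sum_y\|(\eta W\eta)(0,y)\|_s\les L^{-\alpha}$ for every $s<\infty$. The kernels of $\eta$ and $\chi$ are bounded by $C_kL^{-d}(1+|x|/L)^{-k}$. By \eqref{eker}, the terms with $|y|>L^{1+\alpha/d}$ thus contribute $O(L^{-\infty})$. For the other terms, let $e,e'$ be edges based at $0$ and $y$, and set $f_1=\eta\delta_e$, $f_2=\eta\delta_{e'}$ and $Z=L^d(f_1,Tf_2)$. We have $|Z|\les1$, and it is enough to prove that
\begin{equation}\label{econc}
\|Z-\la Z\ra\|_s\les L^{-2\alpha}.
\end{equation}

\step1 Let $\mu(U)=L^d\sum_{z\in U}(|Mf_1|^2+|Mf_2|^2)(z)$. If $a'$ agrees with $a$ outside $U$, then \eqref{eres} gives first $\|M'f_1-Mf_1\|_{\ell^2}\les\|Mf_1\|_{\ell^2(U^+)}$, and then
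\begin{equation}\label{eosc}
|Z(a')-Z(a)|\les\mu(U^+),
\end{equation}
where $\mu$ is computed from $a$. We claim that, for every configuration,
\begin{equation}\label{emu}
\mu(\Z^d)\les1,\qquad\mu(\Z^d\setminus B_{L^2/2})\les L^{-1},\qquad\max_z\mu(\{z\})\les L^{-1/3}.
\end{equation}
The first bound holds because $\|f_i\|_{\ell^2}\le CL^{-d/2}$, and the second follows from \eqref{eker}. For the third, let $e''$ be any edge, let $g$ be the corresponding function of Proposition~\ref{pell}(iii), and let $H=\delta_{e''}-V\nabla g$. Then $\Lambda\Gamma H=\nabla g$, so that $(V^{-1}+\Lambda\Gamma)H=V^{-1}\delta_{e''}$. Applying $T$ yields $M^*\delta_{e''}=H+\Lambda T\Gamma\chi H$. The field $H$ has a decomposition with the same bounds as $\nabla g$. Therefore
\[
|Mf_i(e'')|\les|(f_i,H)|+\|f_i\|_{\ell^2}\|\chi H\|_{\ell^2}\les L^{-d/2}\bigl(L^{1-d/2}+L^{-1/6}\bigr).
\]
Since $d\ge3$, this proves \eqref{emu}.

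\step2 Let $b=\lceil L^{2\alpha}\rceil$. Consider a periodic array of cubes of side $b^2$, separated by corridors of width $b$. For a translate $z$ of the array, let $Z_z$ be the value of $Z$ when the conductances in the corridors and outside $B_{L^2}$ are replaced by $1$. A given site is within distance $\Lambda$ of a corridor for a fraction $\les1/b$ of the translates. By \eqref{eosc} and \eqref{emu}, the average over $z$ of $|Z-Z_z|$ is $\les L^{-2\alpha}$ for every configuration. It remains to show that each $Z_z$ is close to a constant.

Suppose first that the contents of the cubes are independent, each with its true law. By \eqref{eosc} and \eqref{emu}, the sum over the cubes of the squared oscillations of $Z_z$ is bounded by a deterministic $v\les b^{2d}L^{-1/3}\les L^{-1/6}$. A function of independent variables with this property deviates from its mean by more than $t$ with probability at most $2e^{-t^2/(4v)}$, see \cite[Corollary 3]{BLM}. Hence there is a constant $c_z$ such that $|Z_z-c_z|^s$ has expectation $\les L^{-s/12}$ under the product law. Applying \eqref{emix} once for each cube, we see that the true law is at total variation distance $O(L^{-\infty})$ from the product law. Thus $\|Z_z-c_z\|_s\les L^{-1/12}$, and \eqref{econc} follows.
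\end{proof}

We can now write the perturbation series. Define
\[
m=\Lambda^{-1}|D|^2+\chi D^*\bar TD,\qquad R=\frac{DD^*}m,\qquad K=-\chi R,\qquad F_n=W(KW)^{n-1}\xi ,
\]
with $R(0)=0$. Near the origin, $m(p)=p\cdot\bar A_Lp+O(|p|^3)$, where $\bar A_L=\Lambda^{-1}+\bar T(0)$. Since $m\ge|D|^2/\Lambda$, \eqref{eker} and Mikhlin's theorem show that $R$ and $K$ have norm $\les1$ on $L^q(\Omega)$, for $1<q<\infty$.

\begin{prop}[Approximation of the corrector]\label{papprox}
There is a potential field $\Phi$ such that $\xi+\Phi$ is the gradient of a solution $u$ of \eqref{ecorr}, and for all $n,N\ge1$,
\begin{equation}\label{eapprox}
\Bigl\|\Phi+\sum_{i=1}^NRF_i\Bigr\|_2\les L^{-\alpha N},\qquad\|F_n\|_2\les L^{-\alpha(n-1)},\qquad|\la F_n\ra|\les L^{-\alpha n}.
\end{equation}
The matrix $\Ah$ defined from $u$ by \eqref{eAh} is finite and positive definite, and $\bar A_L\to\Ah$ as $L\to\infty$.
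\end{prop}

\begin{proof}
Since $K=\eta K\eta$ and $\eta\xi=\xi$, we have $(KW)^n\xi=(K\eta W\eta)^n\xi$. Proposition~\ref{psmall}, applied along a decreasing sequence of exponents, gives $\|(KW)^n\xi\|_q\les L^{-\alpha n}$ for every $q<\infty$. This yields the second bound in \eqref{eapprox}, and the third because $\la F_n\ra=\la\eta F_n\ra$. With \eqref{eker}, it also yields $\|RF_n\|_4\les L^d$.

\step1 By the Lax--Milgram theorem, there is a unique potential field $\Phi_L$ with $\Gamma\bA_L(\xi+\Phi_L)=0$. We write $\xi+\Phi_L=\nabla u_L$, where $u_L$ is harmonic for $(\cN_L,\cc_L,\PP_L)$. The field $Y=V\nabla u_L$ satisfies $\Lambda\Gamma Y=-\Phi_L$. Hence $T^{-1}Y=\xi+\chi\Phi_L$, and
\[
\Lambda^{-1}\Phi_L+\Gamma T(\xi+\chi\Phi_L)=0 .
\]
Let $\Psi_N=-\sum_{n\le N}RF_n$. Since $(\Lambda^{-1}+\Gamma\bar T\chi)R=\Gamma$ and $\Gamma\bar T\xi=0$,
\[
\Lambda^{-1}\Psi_N+\Gamma T(\xi+\chi\Psi_N)=\Gamma F_{N+1}.
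\]
We subtract the two equations and test with $\chi(\Psi_N-\Phi_L)$. As $T\ge0$ and $\chi^2\le\chi$, we get $\|\chi(\Psi_N-\Phi_L)\|_2\le\Lambda\|F_{N+1}\|_2$. Using the equations once more,
\begin{equation}\label{eL}
\|\Phi_L-\Psi_N\|_2\les L^{-\alpha N}.
\end{equation}

\step2 By \eqref{eL} and the bound on $\|RF_n\|_4$, for every event $\mathcal E$ and every $x$ and $N$,
\[
\la\mathbf 1_{\mathcal E}|\nabla u_L(x)|^2\ra^{1/2}\les L^d\,\mathbb P[\mathcal E]^{1/4}+L^{-\alpha N}.
\]
For $L'\in[L,2L]$, the energy estimate and Proposition~\ref{pell}(ii) therefore give
\[
\|\Phi_{L'}-\Phi_L\|_2\les\|(\bA_L-\bA_{L'})\nabla u_L\|_2=O(L^{-\infty}).
\]
So $\Phi_L$ converges at the rate $O(L^{-\infty})$ to a potential field $\Phi$, and the first bound in \eqref{eapprox} follows. Write $\xi+\Phi=\nabla u$. By \eqref{eagree}, we can pass to the limit in probability in the equations satisfied by $u_L$. Thus $u$ is harmonic for $(\cN,\cc,\PP)$, that is, it solves \eqref{ecorr}.

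\step3 The same argument shows that $\cc_L(0,y)^{1/2}(u_L(y)-u_L(0))$ converges in $L^2(\Omega\times\Z^d)$ at the rate $O(L^{-\infty})$. By \eqref{eform} and stationarity,
\[
\la\nabla u_L\cdot\bA_L\nabla u_L\ra=\frac12\Bigl\la\sum_y\cc(0,y)(u(y)-u(0))^2\Bigr\ra+O(L^{-\infty}).
\]
The first term on the right equals \eqref{eAh}. Indeed, $u$ is harmonic in each hole, so its energy on the edges touching the hole equals the part of the $\cc$-energy that comes from excursions through that hole. By stationarity, the two energies then have the same mean per site. The left-hand side is at least $2|\xi|^2/\Lambda$, and $\Lambda\les1$. Hence $\Ah$ is finite and positive definite.

Finally, the left-hand side equals
\[
\xi\cdot\la\bA_L\nabla u_L\ra=\xi\cdot\bigl(\Lambda^{-1}\xi+\la Y\ra\bigr)=\xi\cdot\bar A_L\xi+\xi\cdot\la T\chi\Phi_L\ra .
\]
By \eqref{eL} with $N=1$, we have $\|\chi\Phi_L\|_2\les L^{-\alpha}$. Since $\xi$ is arbitrary, $\bar A_L\to\Ah$.
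\end{proof}

\section{Expansion in diagrams}\label{sdiag}

We first introduce the class of functions that appear. Let $E=p\cdot\partial_p$ be the generator of dilations. For $n\ge0$ and $0\le h\le\infty$, set
\[
\Pi_{n,h}=\prod_{i=0}^h\ \prod_{di\le k<n}(E-k),\qquad\Pi_n=\Pi_{n,\infty}=\prod_{0\le k<n}(E-k)^{1+\lfloor k/d\rfloor}.
\]
On a closed punctured ball around the origin, of arbitrary fixed radius, let $\cA_h$ be the space of smooth functions for which all the seminorms
\[
\sup_p\,|p|^{|\beta|+1/2-n}\,|\partial^\beta\Pi_{n,h}f(p)|
\]
are finite. These spaces increase with $h$, and we set $\cA=\cA_\infty$. By Proposition~\ref{pA} of the Appendix, $\cA$ consists of the functions with an expansion
\begin{equation}\label{eexp}
f(\rho\theta)\sim\sum_{k\ge0}\sum_{j\le k/d}f_{k,j}(\theta)\rho^k\log^j\rho\qquad(\rho\to0,\ |\theta|=1).
\end{equation}
Let $\cB$ be the Fr\'echet space of functions $g$ on $\R^d\setminus\{0\}$ such that $g(\rho\theta)$ is smooth in $(\rho,\theta)$ up to $\rho=0$. Since $\Pi_{n,0}=\rho^n\partial_\rho^n$, we have $\cB\subset\cA_0$.

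\begin{prop}[Feynman integrals]\label{pfey}
Let $\omega_1,\dots,\omega_s$ be nonzero linear combinations, with real coefficients, of the variables $p,q_1,\dots,q_h\in\R^d$. For $g_1,\dots,g_s\in\cB$ and $v$ smooth with support in a fixed ball, let
\[
I(p)=\int_{(\R^d)^h}v(p,q)\prod_{i=1}^sg_i(\omega_i(p,q))\dd q .
\]
The multilinear map $(v,g_1,\dots,g_s)\mapsto I$ is continuous with values in $\cA_h$. If every $\omega_i$ depends on $q$, it is also continuous with values in $C^{d-1}(\R^d)$.
\end{prop}

\begin{proof}
We argue by induction on $h$. If $h=0$, then $I\in\cB$, and the additional assumption means that $s=0$. Let $h\ge1$.

\step1 Suppose that $v$ is supported in a fixed compact set that avoids the origin. We show that the statement then holds with $\cA_{h-1}$ in place of $\cA_h$. By a partition of unity, we may assume that $v$ is supported near a point $z=(p^0,q^0)\ne0$. We absorb into $v$ the factors with $\omega_i(z)\ne0$. For a coordinate $j$, let $c=(p^0_j,q^0_{1,j},\dots,q^0_{h,j})\in\R^{1+h}$. The remaining $\omega_i$ have scalar coefficients, so they vanish at $(c_0w,\dots,c_hw)$ for every $w\in\R^d$.

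If $p^0\ne0$, choose $j$ with $c_0\ne0$. The substitution $q_l\mapsto q_l+(c_l/c_0)p$ makes every $\omega_i$ independent of $p$, so $I$ is smooth. If $p^0=0$, choose $j$ with $c\ne0$. After a linear change of the variables $q_l$, we may assume that $c=(0,\dots,0,1)$. Then no $\omega_i$ depends on $q_h$. We integrate $v$ in $q_h$ and apply the induction hypothesis.

\step2 In general we may assume, by scaling, that $v$ is supported in the ball of radius $1/2$. Choose a smooth $\psi$, supported in $\{1/2\le|z|\le1\}$, with $\int_0^\infty\psi(z/t)\dd t/t=1$ for $z\ne0$. Then
\begin{equation}\label{escale}
I(p)=\int_0^1t^{dh}J_t(p/t)\frac{\dd t}t,\qquad J_t(p)=\int\psi(p,q)\,v(tp,tq)\prod_ig_i(t\omega_i(p,q))\dd q .
\end{equation}
The maps $t\mapsto g_i(t\,\cdot)$ are smooth from $[0,1]$ to $\cB$. By Step 1, $t\mapsto J_t$ is smooth from $[0,1]$ to $\cA_{h-1}$. Given $n$, Taylor's formula yields
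\[
t^{dh}J_t=\sum_{dh\le k<n}t^kJ^{(k)}+t^n\tilde J_t ,
\]
where $J^{(k)}$ and $\tilde J_t$ are bounded in $\cA_{h-1}$ and vanish for $|p|\ge1$. We have
\[
(E-k)\int_0^1t^kJ^{(k)}(p/t)\frac{\dd t}t=-\int_0^1\frac{\mathrm d}{\mathrm dt}\bigl[t^kJ^{(k)}(p/t)\bigr]\dd t=-J^{(k)}(p).
\]
Since $\Pi_{n,h}=\Pi_{n,h-1}\prod_{dh\le k<n}(E-k)$, the contribution of $J^{(k)}$ satisfies the required bounds. So does that of $\tilde J_t$, because $E$ commutes with dilations and
\[
\int_0^1t^{n-|\beta|}\,|p/t|^{n-1/2-|\beta|}\frac{\dd t}t=2|p|^{n-1/2-|\beta|}.
\]
Under the additional assumption, $J_t$ is bounded in $C^{d-1}$. The integral \eqref{escale} then converges in $C^{d-1}$, since $dh>d-1$.
\end{proof}

We turn to the covariances of the fields $F_n$. Consider a partition of $\{1,\dots,\nu\}$ without singletons. An index $i<\nu$ is a \emph{cut} if $\{1,\dots,i\}$ is a union of blocks. A \emph{diagram} $\pi$ of order $\nu$ is such a partition, possibly with one \emph{marked} index $n<\nu$ that is not a cut. It is \emph{irreducible} if it has no cut. Its graph has the blocks as vertices and, for each unmarked $i<\nu$, an edge from the block of $i$ to the block of $i+1$. This graph is connected.

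For the moment, multiply $K$ by $1-\chi_0(p/\varepsilon)$, so that its kernel is summable. Expand the kernel of $\la(WK)^{\nu-1}W\ra$ in cumulants of the $\nu$ centered factors $W$. This gives a sum over unmarked diagrams. If the $n$th factor $K$ is replaced by the constant kernel $\xi\xi^{\mathsf T}$, the kernel becomes $\la F_n(x)F_{\nu-n}(y)^{\mathsf T}\ra$. It is then a sum over the diagrams marked at $n$, plus a constant coming from the partitions for which $n$ is a cut.

The Fourier transform of the contribution of $\pi$ is given by the usual Feynman rules. Introduce momenta $p_0,\dots,p_\nu\in\T^d$, subject to
\begin{equation}\label{econs}
p_0=p_\nu=p,\qquad p_n=0\ \text{ if $n$ is marked},\qquad\sum_{i\in b}(p_{i-1}-p_i)=0\ \text{ for each block }b .
\end{equation}
Let $q_1,\dots,q_h$ be the momenta of the edges outside a spanning tree. Then \eqref{econs} determines each $p_i$ as a combination $\omega_i(p,q)$ with coefficients in $\{0,\pm1\}$. The Fourier transform is the matrix
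\begin{equation}\label{eTheta}
\Theta_\pi(p)=\int_{(\T^d)^h}v_\pi(p,q)\Bigl[\,\bigotimes_{i<\nu\text{ unmarked}}K(\omega_i(p,q))\Bigr]\dd q .
\end{equation}
Here the tensor $v_\pi$ is the product over the blocks of the Fourier transforms of the cumulants, each taken with one point fixed, and contracted with $\xi\xi^{\mathsf T}$ in the marked case. A block of size $j$ has $2j-1$ free points, so Proposition~\ref{ploc} gives
\begin{equation}\label{ev}
|\partial^\beta v_\pi|\les L^{2d\nu+|\beta|}.
\end{equation}
As $\varepsilon\to0$, the regularized symbol converges to $K$ boundedly and at every point, since $K(0)=0$. The fields $F_n$ converge in $L^2(\Omega)$, and \eqref{eTheta} converges by dominated convergence. All these formulas therefore hold for $K$ itself.

Two stationary fields have a joint spectral measure, defined by $\la F(x)\cdot F'(0)\ra=\int e^{ip\cdot x}\sigma_{F,F'}(\mathrm dp)$, and $\|\sigma_{F,F'}\|_{\rm TV}\le\|F\|_2\|F'\|_2$. Since $R$ annihilates constants, we have shown that
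\begin{equation}\label{eSnu}
\sum_{n+n'=\nu}\sigma_{RF_n,RF_{n'}}=|D|^2S_L^{(\nu)}\dd p,\qquad S^{(\nu)}_L=\frac1{m^2}\sum_{\pi\text{ marked, of order }\nu}D^*\Theta_\pi D .
\end{equation}
The cuts divide a diagram into irreducible diagrams $\pi_0,\dots,\pi_s$. No block straddles a cut, so
\begin{equation}\label{efact}
\Theta_\pi=\Theta_{\pi_0}K\Theta_{\pi_1}\cdots K\Theta_{\pi_s}.
\end{equation}
Let $\Sigma^{(\nu)}$ and $Q^{(\nu)}$ be the sums of $\Theta_\pi$ over the irreducible diagrams of order $\nu$ that are, respectively, unmarked and marked. By \eqref{efact}, reducible diagrams vanish at $p=0$. Hence $\Sigma^{(\nu)}(0)\xi=\la F_\nu\ra$ for every $\xi$, and by \eqref{eapprox},
\begin{equation}\label{eSigma}
|\Sigma^{(\nu)}(0)|\les L^{-\alpha\nu}.
\end{equation}

\begin{prop}[Estimates on the diagrams]\label{pdiag}
If $\pi$ is irreducible, then $\Theta_\pi$ is of class $C^{d-1}$. The function $S_L^{(\nu)}$ is smooth on $\T^d\setminus\{0\}$, and for all $n$ and $\beta$,
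\begin{align}
|\partial^\beta S_L^{(\nu)}(p)|&\les L^{2d\nu}|p|^{-3}\bigl(L+|p|^{-1}\bigr)^{|\beta|},\label{ecrude}\\
|p|^{|\beta|}\,\bigl|\partial^\beta\Pi_n(|p|^2S_L^{(\nu)})\bigr|&\les L^{2d\nu}(L|p|)^{n-1/2}\qquad(|p|\le1/L).\label{eann}
\end{align}
\end{prop}

\begin{proof}
If $\omega_i$ vanishes identically for some unmarked $i$, then $\Theta_\pi=0$. We discard these diagrams. The combination $\omega_i$ is independent of $q$ only if the edge $i$ is a bridge of the graph. In that case, either $i$ is a cut, or the indices between $i$ and the mark form a union of blocks. The second possibility forces $\omega_i=0$ by \eqref{econs}. For an irreducible diagram, every $\omega_i$ in \eqref{eTheta} thus depends on $q$.

The integrand of \eqref{eTheta} is supported where all $|q_l|\le2/L$. For $|p|\le5\nu/L$ and $L$ large, the periodicity plays no role. We divide all momenta by $L$ and apply Proposition~\ref{pfey}, after multiplying $v_\pi(\cdot/L)$ by a fixed cutoff. By \eqref{eker}, each seminorm of $K(\cdot/L)$ in $\cB$ is $\les1$. By \eqref{ev}, each seminorm of $\Theta_\pi(\cdot/L)$ in $\cA$, on the ball of radius $5\nu$, is therefore $\les L^{2d\nu}$. We also obtain the $C^{d-1}$ regularity in this region.

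Suppose next that $|p|>4\nu/L$. If $1$ and $\nu$ lie in different blocks, then \eqref{econs} for the block of $1$ shows that $\Theta_\pi(p)=0$. If they lie in the same block, the $\omega_i$ in \eqref{eTheta} do not depend on $p$, and $|\partial^\beta\Theta_\pi|\les L^{2d\nu+|\beta|}$ by \eqref{ev}.

Since $|\partial^\beta(D/m)|\les|p|^{-1-|\beta|}$, we obtain \eqref{ecrude}. The function $|p|D/m$, evaluated at $p/L$, has seminorms $\les1$ in $\cB$. Multiplication is continuous from $\cB\times\cA$ to $\cA$ by Proposition~\ref{pA}, and \eqref{eann} follows.
\end{proof}

The factor $L^{2d\nu}$ is very large. What matters is that it depends neither on $n$ nor on $\beta$.

\section{Proof of Theorem~\ref{tmain}}\label{sproof}

Let $S_{L,N}=\sum_{\nu=2}^NS_L^{(\nu)}$. By \eqref{eapprox} and \eqref{eSnu},
\begin{equation}\label{eL1}
\bigl\||D|^2S_L^{(\nu)}\bigr\|_{L^1(\T^d)}\les L^{1-\alpha\nu},\qquad\bigl\|\sigma_{\Phi,\Phi}-|D|^2S_{L,N}\dd p\bigr\|_{\rm TV}\les L^{1-\alpha N}.
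\end{equation}
In particular $\sigma_{\Phi,\Phi}$ has a density, which we write as $|D|^2S$. The function $S$ is even and nonnegative. We first turn \eqref{eL1} into pointwise estimates, then show that $|p|^2S\in\cA$, and finally identify the first terms of its expansion.

\step1 Let $c_0=2d+5$. For $|p|\ge L^{-2}$, set $\varrho=\frac12\min(|p|,1/L)$. We claim that $S$ is smooth on $\T^d\setminus\{0\}$, and that for every $\beta$,
\begin{equation}\label{epoint}
\varrho^{|\beta|}|\partial^\beta S_L^{(\nu)}(p)|\les L^{c_0-\alpha\nu},\qquad\varrho^{|\beta|}|\partial^\beta(S-S_{L,N})(p)|\les L^{c_0-\alpha N}.
\end{equation}
Consider $g(z)=S^{(\nu)}_L(p+\varrho z)$ on the unit ball. By \eqref{eL1}, $\|g\|_{L^1}\les L^{c_0-\alpha\nu}$. By \eqref{ecrude}, $\|g\|_{C^k}\les L^{2d\nu+6}$ for every $k$. The Gagliardo--Nirenberg inequality reads
\[
\|g\|_{C^j}\le C\|g\|_{L^1}^{1-\vartheta}\|g\|_{C^k}^{\vartheta},\qquad\vartheta=\frac{j+d}{k+d}.
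\]
Since $k$ can be taken arbitrarily large, the first bound in \eqref{epoint} follows.

The same argument gives the second bound for $S_{2L,N}-S_{L,N}$ in place of $S-S_{L,N}$. If $\alpha N>c_0+|\beta|$, we can sum it over the scales $2^iL$, $i\ge0$. By \eqref{eL1}, the limit of $S_{2^iL,N}$ is $S$. This proves the smoothness of $S$, and the second bound for such $N$. For smaller $N$, we add the missing terms $S_L^{(\nu)}$ and use the first bound.

\step2 We show that $f=|p|^2S$ belongs to $\cA$ on the unit ball. Given $n$, choose $N$ with $\alpha N\ge c_0+2n$, and then $n'=2dN+2n+1$. For small $p$, take $L=|p|^{-1/2}$. We apply \eqref{epoint} to $S-S_{L,N}$ and \eqref{eann} to $S_{L,N}$. For every $\beta$, this gives
\[
|p|^{|\beta|}|\partial^\beta\Pi_{n'}f(p)|\les L^{c_0-\alpha N}+L^{2dN-n'+1/2}\les|p|^n .
\]
Thus $g=\Pi_{n'}f$ satisfies
\begin{equation}\label{esym}
|\partial^\beta g(p)|\le C_\beta|p|^{n-1/2-|\beta|}\qquad(0<|p|\le1,\text{ all }\beta).
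\end{equation}
The quotient $\Pi_{n'}/\Pi_n$ is a product of factors $E-k$ with $k\ge n$. For such $k$, if $g$ is smooth away from the origin and $(E-k)g$ satisfies \eqref{esym}, then so does $g$, because
\[
g(\rho\theta)=\rho^kg(\theta)-\rho^k\int_\rho^1t^{-k}\bigl((E-k)g\bigr)(t\theta)\frac{\dd t}t .
\]
Removing these factors one at a time, we find that $\Pi_nf$ satisfies \eqref{esym}. Hence $f\in\cA$. We record that the bounds on its seminorms depend on $\mathbb P$ only through the constants in \eqref{emix} and in Proposition~\ref{ptrace}.

\step3 We now compare coefficients of order $k<d$. For $n>k$, the number $k$ is a simple root of $\Pi_n$. Let $\Pi_n^{(k)}$ be the polynomial $\Pi_n/(E-k)$, normalized to take the value $1$ at $k$. For $g\in\cA$, the function $\rho^{-k}\Pi_n^{(k)}g(\rho\theta)$ tends to $g_{k,0}(\theta)$ as $\rho\to0$. Integrating its derivative gives
\[
|g_{k,0}(\theta)|\le\rho^{-k}|\Pi_n^{(k)}g(\rho\theta)|+C\int_0^\rho t^{-k}|\Pi_ng(t\theta)|\frac{\dd t}t .
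\]
We take $\rho=L^{-2}$, and $g=|p|^2S_L^{(\nu)}$ or $g=|p|^2(S-S_{L,N})$. By \eqref{eann} and Step 2, the integral is smaller than any given power of $1/L$ when $n$ is large. By \eqref{epoint},
\begin{equation}\label{ecoef}
\bigl|(|p|^2S_L^{(\nu)})_{k,0}\bigr|\les L^{2k+c_0-\alpha\nu},\qquad\bigl|f_{k,0}-(|p|^2S_{L,N})_{k,0}\bigr|\les L^{2k+c_0-\alpha N}.
\end{equation}
We fix $N$ with $\alpha N>2d+c_0$.

For $|p|\le1/L$ we have $K=-DD^*/m$. By \eqref{efact}, the contribution of a diagram to $S_L^{(\nu)}$ is then
\begin{equation}\label{echain}
(-1)^sm^{-s-2}\prod_{i=0}^sD^*\Theta_{\pi_i}D ,
\end{equation}
where $s+2\le\nu$ and exactly one of the $\pi_i$ is marked. The $\Theta_{\pi_i}$ are of class $C^{d-1}$, while $m$ and $D$ are smooth. By Taylor's formula, the term of degree $k-2$ in the expansion of $S_{L,N}$ is a homogeneous polynomial divided by $(p\cdot\bar A_Lp)^{N+k}$. Letting $L\to\infty$ in \eqref{ecoef}, we deduce that
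\[
s_k(p)=|p|^{k-2}f_{k,0}(p/|p|)\qquad(k<d)
\]
is a homogeneous polynomial divided by $(p\cdot\Ah p)^{N+k}$. In particular $s_k$ has the parity of $k$. Since $S$ is even, $s_k=0$ for odd $k<d$.

\step4 We identify $s_0$. Write $s^{(\nu)}=(|p|^2S_L^{(\nu)})_{0,0}$. Let $p\to0$ in \eqref{echain}, and sum over the irreducible pieces and over the $s+1$ positions of the marked one. This gives the following identity of formal power series in $t$:
\[
\Bigl(\theta\cdot\bar A_L\theta+\sum_\nu t^\nu\,\theta\cdot\Sigma^{(\nu)}(0)\theta\Bigr)^2\sum_\nu t^\nu s^{(\nu)}(\theta)=\sum_\nu t^\nu\,\theta\cdot Q^{(\nu)}(0)\theta .
\]
Truncate the three sums at $\nu=N$, and set $t=1$. The two sides now differ by finitely many products of total order larger than $N$. By \eqref{eSigma} and \eqref{ecoef}, these are $\les L^{c_0-\alpha N}$. As $L\to\infty$, the left-hand side tends to $(\theta\cdot\Ah\theta)^2s_0(\theta)$. This function is thus a nonnegative limit of quadratic forms on the sphere. Consequently,
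\[
s_0(p)=\frac{p\cdot\mathsf Q^{(\xi)}p}{(p\cdot\Ah p)^2}
\]
for a positive semi-definite matrix $\mathsf Q^{(\xi)}$. This is the Fourier transform of \eqref{defK}.

\step5 Since $S\le C|p|^{-2}$ and $d\ge3$, the function $S$ is integrable. By the spectral theorem, $\phi_\xi=|D|^{-2}D^*\Phi$ is a centered, square-integrable stationary field with $\nabla\phi_\xi=\Phi$. By Proposition~\ref{papprox} it is a corrector, and
\[
\la\phi_\xi(0)\phi_\xi(x)\ra=\int_{\T^d}e^{ip\cdot x}S(p)\dd p .
\]
Proposition~\ref{pF} of the Appendix gives \eqref{efull}, and Steps 3 and 4 describe its terms of order $k<d$. The case $n=2$ is \eqref{emain}, because $2<d$.

It remains to prove uniqueness. The difference $w$ of two correctors is stationary, square-integrable, and harmonic for $(\cN,\cc,\PP)$. The variable $\sum_y\cc(0,y)$ has all moments by Proposition~\ref{ptrace}. We multiply the equation at $0$ by $\arctan w(0)$ and use stationarity, to get
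\[
\Bigl\la\sum_y\cc(0,y)\,(w(y)-w(0))\,(\arctan w(y)-\arctan w(0))\Bigr\ra=0 .
\]
By Proposition~\ref{ptrace}(ii), $w$ is constant on $\cN$, and hence on $\Z^d$. It is centered, so it vanishes by ergodicity. \qed

\section{Proof of Proposition~\ref{popt}}\label{sopt}

Let $\delta\le1/2$ and $\varsigma^2=\la b_e^2\ra$. In $L^2(\Omega)$, we have $\nabla\phi_\xi=\sum_{n\ge1}(-\delta\Gamma b)^n\xi$. The law of $b$ is symmetric, so
\[
|D|^2S=|D|^2(\delta^2S_2+\delta^4S_4)+O(\delta^6)\quad\text{in }L^1(\T^d),\qquad S_2=\varsigma^2\frac{|D_1|^2}{|D|^4}.
\]
To compute $S_4$, we expand the covariance of $b\Gamma b\xi$ with itself, and the two covariances of $b\Gamma b\Gamma b\xi$ with $b\xi$, at edges $e,e'$. In each of the three, one pairing of the four factors $b$ gives $\varsigma^4\Gamma(e,e')^2\xi(e)\xi(e')$. The other pairings and the fourth cumulant give a constant, multiples of $\mathbf 1_{e=e'}$, and multiples of $\Gamma(e,e')\xi(e')^2$ and of its transpose. Since $D^*\Gamma=D^*$, there are constants $c_i$ such that
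\[
S_4=\frac{\sum_ic_i|D_i|^2+3\varsigma^4|D_1|^2w}{|D|^4},\qquad w(p)=\sum_x\gamma(x)^2\cos(p\cdot x).
\]
Here $\gamma$ is the kernel of $\Gamma_{11}=|D_1|^2/|D|^2$. It is a second difference of the Green function of the lattice Laplacian, so that $\gamma(x)=c|x|^{-d}(1-dx_1^2/|x|^2)+O(|x|^{-d-1})$ with $c\ne0$. The function $w$ is the convolution of $\Gamma_{11}$ with itself on $\T^d$. Splitting off the smooth part of $\Gamma_{11}$ and applying Proposition~\ref{pfey} with $h=1$, we see that $w\in\cA$.

\step1 We check that the expansion in $\delta$ passes to the coefficients. The function $g=\delta^{-4}|p|^2(S-\delta^2S_2-\delta^4S_4)$ is $O(\delta^2)$ in $L^1$. Its seminorms in $\cA$ are $O(\delta^{-4})$, by the uniformity recorded in Step 2 of Section~\ref{sproof}. The sum of the terms of order less than $n$ in its expansion thus has average modulus at most $C(\delta^2\rho^{-d}+\delta^{-4}\rho^{n-1/2})$ on $\{\rho\le|p|\le2\rho\}$. The functions $t^k\log^jt$ are linearly independent on $[1,2]$. For $k\le d$, it follows that
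\[
\|g_{k,j}\|_{L^1(S^{d-1})}\le C\rho^{-d}|\log\rho|^n\bigl(\delta^2\rho^{-d}+\delta^{-4}\rho^{n-1/2}\bigr).
\]
With $n=10d$ and $\rho=\delta^{1/(2d)}$, this tends to $0$ with $\delta$. Hence the coefficients of order $k\le d$ of $S$ are those of $\delta^2S_2+\delta^4S_4$, up to $o(\delta^4)$ in $L^1(S^{d-1})$.

By Proposition~\ref{pF}, we have to show that certain terms in the expansion of $S$ are not polynomials. Homogeneous polynomials of a given degree form a closed subspace of $L^1(S^{d-1})$, so it suffices to check this at leading order in $\delta$.

\step2 The term of degree $0$ in $S_2/\varsigma^2$ is
\[
\frac{p_1^2\sum_jp_j^4}{6|p|^6}-\frac{p_1^4}{12|p|^4}.
\]
It equals $1/12$ at $\mathbf e_1$ and $0$ at $\mathbf e_2$, so it is not constant. Thus $\sK_{2,0}\ne0$.

\step3 In $\delta^2S_2+\delta^4S_4$, odd orders and logarithms can only come from $w$. Let $\tilde w$ be $w$ minus its Taylor polynomial of degree $d-1$. It is obtained by replacing the cosine with its Taylor remainder, which has constant sign on $\R$.

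If $d$ is odd, the modulus of this remainder at $t$ is comparable to $\min(|t|^{d+1},|t|^{d-1})$. Hence $|\tilde w(p)|$ is comparable to $|p|^d$. The term of degree $d-2$ in $S_4$ is then nonzero. It is an even function of odd degree, so it is not a polynomial.

If $d=4$, splitting the sum at $|x|=1/|p|$ gives
\[
\tilde w(p)=-\frac{c^2}{24}P(p)\log|p|+O(|p|^4),\qquad P(p)=\int_{S^3}(p\cdot\theta)^4(1-4\theta_1^2)^2\dd\theta .
\]
The leading coefficient of $\log|p|$ in $S_4$ is thus a nonzero multiple of $p_1^2P(p)/|p|^4$. At the complex point $\mathbf e_1+i\mathbf e_2$, the denominator vanishes, while the numerator equals $\int_{S^3}(\theta_1^2+\theta_2^2)^4\dd\theta>0$. This coefficient is therefore not a polynomial, and $\sK_{4,1}\ne0$. \qed

\appendix
\section{Basic facts on asymptotic expansions}

\begin{prop}\label{pA}
A function $f$ belongs to $\cA$ if and only if there are smooth functions $f_{k,j}$ on the unit sphere such that, for every $n$, the difference between $f$ and the sum of the terms with $k<n$ in \eqref{eexp} satisfies \eqref{esym}. The coefficients and the remainders are controlled by the seminorms of $f$, and conversely. Multiplication is continuous from $\cB\times\cA$ to $\cA$.
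\end{prop}

\begin{proof}
On a ray, the kernel of $\Pi_n$ is spanned by the functions $\rho^k\log^j\rho$ with $k<n$ and $j\le k/d$. This shows that the condition is sufficient. For $k<n$, the map $g\mapsto\int_0^1t^{-k}g(t\,\cdot)\dd t/t$ is a right inverse of $E-k$ that preserves \eqref{esym}. If $f\in\cA$, composing these maps yields a function $g_n$ that satisfies \eqref{esym} and $\Pi_ng_n=\Pi_nf$. Then $f-g_n$ lies in the kernel of $\Pi_n$ on each ray. Its coefficients are linear combinations of its radial derivatives at $\rho=1$, so they are smooth in $\theta$. They do not depend on $n$, by the uniqueness of asymptotic expansions. The last statement follows by multiplying expansions.
\end{proof}

\begin{prop}\label{pF}
Let $S$ be smooth on $\T^d\setminus\{0\}$, and assume that $f=|p|^2S\in\cA$. Let $s_k(\rho\theta)=\sum_{j\le k/d}f_{k,j}(\theta)\rho^{k-2}\log^j\rho$. Away from the origin, the inverse Fourier transform of $s_k$ on $\R^d$ has the form $\sum_{j\le k/d}\sK_{k,j}(x)\log^j|x|$, with $\sK_{k,j}$ smooth and homogeneous of degree $2-d-k$. It vanishes there if and only if $s_k$ is a polynomial. Likewise, $\sK_{d,1}=0$ if and only if the coefficient of $\log|p|$ in $s_d$ is a polynomial. The Fourier coefficients of $S$ have the expansion \eqref{efull}.
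\end{prop}

\begin{proof}
The function $s_k$ is locally integrable. The transform of $\chi_0s_k$ is smooth. By integration by parts, the transform of $(1-\chi_0)s_k$ is smooth away from the origin and decays faster than any power. The Fourier transform exchanges $E-k+2$ and $-(E+d+k-2)$, and $(E-k+2)^{1+\lfloor k/d\rfloor}s_k=0$. This gives the stated form. It also shows that $-\sK_{d,1}$ is the transform of the coefficient of $\log|p|$ in $s_d$. A tempered distribution has its transform supported at the origin exactly when it is a polynomial.

The derivatives of order $\beta$ of $S-\chi_0\sum_{k\le n}s_k$ are bounded on $\T^d$ by $C|p|^{n-3/2-|\beta|}$. We decompose this function into smooth pieces supported where $|p|$ is of order $2^{-i}$. By integration by parts, the $i$th piece contributes at most $C_l2^{-i(d+n-3/2)}(1+2^{-i}|x|)^{-l}$ to the Fourier coefficient at $x$, for every $l$. The sum over $i$ is $O(|x|^{3/2-d-n})$. Moving the term $k=n$ into the error gives \eqref{efull}.
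\end{proof}

\end{document}
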